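\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\epsilon}
\newcommand{\bx}[1]{\langle #1\rangle}

\begin{document}

\title{On monochromatic polynomial configurations and the Bergelson--Leibman Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a polynomial configuration of Deuber type, such as $\{y,x,x+y^2\}$ or $\{y,x,x+y,x+2y,x+y^2\}$. We show that it occurs monochromatically in every $k$-colouring of $\{1,\dots,N\}$ once $N\geq 2^{2^{k^{O(1)}}}$; already in these examples two exponentials are needed. We also show that for arbitrary integer polynomials $P_1,\dots,P_\ell$ vanishing at $0$, a subset of $\{1,\dots,N\}$ with no non-trivial progression $x+P_1(y),\dots,x+P_\ell(y)$ has density $O(\exp(-(\log\log N)^c))$.
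\end{abstract}

\maketitle

\section{Introduction}

In \cite{San2}, Sanders studied how large $N$ must be before every $k$-colouring of $[N]:=\{1,\dots,N\}$ has a monochromatic solution to $x-y=z^2$. That some $N$ suffices is due to Bergelson \cite{Ber96}, and Sanders placed the threshold between a double and a triple exponential in $k$.

Bergelson's result is the first non-linear case of a much wider theory. Bergelson and Leibman \cite{BL} extended van der Waerden's theorem to polynomial progressions, and Bergelson, Johnson and Moreira \cite{BJM} did the same for Deuber's theorem, which contains the partition regularity theorems of Schur, Brauer, Folkman and Rado. For linear configurations doubly exponential bounds were proved by Sanders \cite{San1} and, in Brauer's case, by Chapman and Prendiville \cite{CP}. For general polynomial progressions the bounds we know of are the primitive recursive ones of Shelah \cite{She}. We shall show that two exponentials are always enough.

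\begin{theorem}\label{thm.col}
Suppose that for each $1\leq j\leq m$ we have a finite set $\cF_j\subset\Q[t_0,\dots,t_{j-1}]$ of polynomials with zero constant term, and $0\in\cF_j$. Then there is $C$ such that if $k\geq2$ and $N\geq 2^{2^{k^C}}$, then for every $k$-colouring of $[N]$ there are $t_0,\dots,t_m$ for which
\[
t_0\quad\text{and}\quad t_j+f(t_0,\dots,t_{j-1})\qquad(1\leq j\leq m,\ f\in\cF_j)
\]
are distinct elements of $[N]$ of the same colour.
\end{theorem}

The equation $x-y=z^2$ is the case $m=1$, $\cF_1=\{0,t_0^2\}$. Whenever $\cF_1$ contains a non-linear polynomial $P$ the theorem is best possible apart from the value of $C$, by the colouring in \cite{San2}. Indeed, take $a\geq2$ with $|P(z)|\geq z^{3/2}$ for $z\geq a$, and use one colour for each integer below $a$ and one for each interval $[a^{(3/2)^i},a^{(3/2)^{i+1}})$. If $t_0$ lies in such an interval then $|P(t_0)|$ exceeds its length, so for large $k$ we need $N\geq 2^{2^{\Omega(k)}}$.

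The same ideas apply to the density theorem of \cite{BL}, for which Gowers \cite{Gow2} asked for reasonable bounds.

\begin{theorem}\label{thm.den}
Suppose that $P_1,\dots,P_\ell\in\Z[y]$ are distinct and have zero constant term. Then there is $c>0$ such that if $N\geq3$ and $A\subset[N]$ contains no $\ell$ distinct elements $x+P_1(y),\dots,x+P_\ell(y)$ with $x\in\Z$ and $y\in\N$, then
\[
\#A=O\big(N\exp(-(\log\log N)^c)\big).
\]
\end{theorem}

Earlier work treats special families. Prendiville \cite{Pre} obtained density $(\log\log N)^{-c}$ for multiples of one monomial, and Altman and Sawhney \cite{AS} obtained $(\log\log\log N)^{-c}$ for multiples of one polynomial; Theorem \ref{thm.den} improves both. Polynomials of distinct degrees were handled by Peluse and Prendiville \cite{PP} and Peluse \cite{Pel}, and there Shao and Wang \cite{SW} have the stronger bound $(\log N)^{-c}$; see \cite{BGS} for further cases. For arithmetic progressions our bound is that of Leng, Sah and Sawhney \cite{LSS1}. Much stronger bounds for arithmetic progressions, and for $\ell=2$, appear in the recent preprints \cite{OA1,OA2}, which we do not use.

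The obstacle to a density increment argument is that an inhomogeneous configuration changes on passing to a subprogression. We pass instead to sets of the form $\{n_1w+n_2w^2+\dots+n_rw^r: 0\leq n_j<L\}$, which preserve it. Each increment divides $r$ by at least a constant, so we have to start in very high dimension. A direct use of the inverse theorem for the Gowers norms would then lose a factor exponential in $r$, and cost a third exponential in Theorem \ref{thm.col}. The main technical point is Proposition \ref{prop.flat}, where the loss is only quasipolynomial in $r$.

Our one deep input on Gowers norms is the inverse theorem of Leng, Sah and Sawhney \cite{LSS2}. Multiplicative increments go back to Heath-Brown and Szemer\'edi (see \cite{GT1}), and tracking the maximal density of every colour at once comes from \cite{CP,San1}. Other borrowed ideas are credited where they are used.

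\subsection*{Notation}
Implied constants may depend on the polynomials and on the orders of the Gowers norms, but on nothing else. We write $\bx{L}:=\{0,\dots,L-1\}$, $e(\theta):=\exp(2\pi i\theta)$, $\|\theta\|$ for the distance from $\theta$ to $\Z$, and $E_C(x):=\lceil\exp((\log x)^C)\rceil$ for $x\geq4$. A function is \emph{bounded} if it takes values in $[-1,1]$. We identify a finite set with its uniform measure, and write $\tilde\mu$ for the reflection of a measure $\mu$. We call $z$ an \emph{$\eps$-period} of $\mu$ if translation by $z$ moves $\mu$ by at most $\eps$ in total variation.

\section{The argument}

We work in $R:=u\Z[u]$, and return to the integers by putting $u=1$. A \emph{monomial} is an element $w=qu^d$ with $q,d\in\N$, and a \emph{grid} is a set
\[
\cG(w;r,L):=\{n_1w+n_2w^2+\dots+n_rw^r:n_1,\dots,n_r\in\bx{L}\}.
\]
For any integers $n_j$, the element $\sum_{j=1}^rn_jw^j$ is an $L^{-1}\sum_j|n_j|$-period of this grid. Substituting a monomial for $u$ is an injective ring homomorphism, so it takes grids to grids and configurations to configurations. Both theorems come from iterating the next result, which is proved in \S\ref{sec.count}.

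\begin{proposition}\label{prop.key}
Suppose that $\cF$ is a set of $\ell\geq2$ polynomials in $m$ variables with zero constant terms and coefficients in $c^{-1}\Z$, where $c\in\N$. Then there are $b,C\in\N$ with the following property.

Let $\eps\in(0,\frac12]$, $r,L\geq2$ and $M\geq L^{E_C(r/\eps)}$. Let $w\in cR$ be a monomial, $\bv\in(cR)^m$, and $Y:=\cG(w;br,M)$. Let $B=\cG(u;r_0,L_0)$ contain $Y$ and have $f(\bv+\by)$ as an $\eps$-period for all $f\in\cF$ and $\by\in Y^m$. Suppose that $A\subset R$ has density $\alpha$ on $B$, that $\alpha\leq\beta\leq1$, and that $\rho:Y^m\to[0,1]$. Then at least one of the following holds:
\begin{enumerate}
\item there is $q\in\N$ such that $\cG(qw^b;r,L)\subset Y$ and $A$ has density greater than $\beta$ on some translate of this grid;
\item
\[
\E_{x\in B,\,\by\in Y^m}\rho(\by)\prod_{f\in\cF}1_A(x+f(\bv+\by))\geq\beta^{\ell-1}\big(\beta-\ell(\beta-\alpha)\big)\E\rho-O(\eps).
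\]
\end{enumerate}
\end{proposition}

By substitution and translation we may use any translate of $\cG(w_0;r_0,L_0)$ as $B$, provided that $w$ and the coordinates of $\bv$ lie in $cw_0\Z[w_0]$.

\begin{proof}[Proof of Theorem \ref{thm.den}]
We may assume $\ell\geq2$. Write $\alpha:=\#A/N$, let $\eps$ be a small constant multiple of $\alpha^\ell$, and let $T$ be an integer which is a large constant multiple of $\log(4/\alpha)$. Take $b$ and $C$ from Proposition \ref{prop.key} for $\cF:=\{P_1,\dots,P_\ell\}$.

Put $r_T=L_T:=2$, and working backwards put $M_i:=L_{i+1}^{E_C(r_{i+1}/\eps)}$. Choose $r_i=O(r_{i+1})$ and $L_i=M_i^{O(1)}$ so that $\cG(u;r_i,L_i)$ contains $\cG(u;br_{i+1},M_i)$ and has all values of the $P_j$ on the latter as $\eps$-periods. Then
\[
r_0\leq(4/\alpha)^{O(1)}\quad\text{and}\quad\log\log L_0\leq(\log(4/\alpha))^{O(1)},
\]
so it is enough to show $N<r_0L_0$.

Suppose not, and put $A':=\{z\in R:z(1)\in A\}$. Averaging over the translates by $xu$ with $-r_0L_0<x\leq N$, we see that $A'$ has density at least $\alpha/2$ on a translate of $\cG(u;r_0,L_0)$.

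Suppose that at stage $i$ it has density $\alpha_i\geq\alpha/2$ on a translate of $\cG(w_i;r_i,L_i)$. Apply the proposition with $w:=w_i$, $\bv:=0$, parameters $r_{i+1},L_{i+1},M_i$, and $\beta:=\min\{1,(1+1/2\ell)\alpha_i\}$. For $\rho$ take the indicator of those $y$ for which $y(1)>0$ and the $P_j(y(1))$ are distinct. Since $y(1)$ takes no value with probability more than $1/M_i$, we have $\E\rho\geq\frac12$.

The right hand side in (2) is then positive while the left is zero, so (1) holds. In particular $\beta<1$, and we can go on to stage $i+1$ with $\alpha_{i+1}>(1+1/2\ell)\alpha_i$. This cannot happen $T$ times.
\end{proof}

For Theorem \ref{thm.col} we may assume that $t_0\in\cF_j$ for all $j$. Write $\cK_m(t_0,\dots,t_m)$ for the configuration in that theorem. We induct on a counting statement.

\begin{lemma}\label{lem.col}
There is $C_m$ such that for all $k,r,L\geq2$ there are
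\[
r^*\leq r\exp(k^{C_m})\quad\text{and}\quad L^*\leq L^{\exp((k+\log r)^{C_m})}
\]
with the following property. For every $k$-colouring of $\cG(u;r^*,L^*)$ there is a colour class $A$, a grid $\cG(w;r,L)\subset\cG(u;r^*,L^*)$, and $\bv\in R^{m+1}$, such that $\cK_m(\bv+\by)\subset A$ for a proportion at least $k^{-C_m}$ of the $\by\in\cG(w;r,L)^{m+1}$.
\end{lemma}

\begin{proof}
The case $m=0$ is the pigeonhole principle. For $m\geq1$, take $\ell,c,b,C$ as in Proposition \ref{prop.key} for $\cF_m$, with $C\geq2$. Put $\sigma:=k^{-C_{m-1}}$, $\kappa:=\sigma/4\ell$ and $T:=\lceil2k/\kappa\rceil+1$, and let $\eps$ be a small constant multiple of $\sigma^{\ell+1}/k$.

Put $(r_T,L_T):=(r,L)$ and work backwards. Let $M_i:=L_{i+1}^{E_C(r_{i+1}/\eps)}$, and let $(r_i',L_i')$ be the pair supplied by the case $m-1$ for $(br_{i+1},M_i)$. Write $H_i:=\cG(cu;r_i',L_i')$. Choose $r_i=O(r_i')$ and $L_i=(c^{r_i'}r_i'L_i'/\eps)^{O(1)}$ so that $\cG(u;r_i,L_i)$ contains $H_i$, and has as $\eps$-periods all elements of $H_i$ and all values of the $f\in\cF_m$ on $(H_i+H_i-H_i)^m$.

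Each step multiplies $r_i$ by at most $\exp(k^{O(1)})$, and there are $k^{O(1)}$ steps. Hence each step multiplies $\log L_i$ by at most $\exp((k+\log r)^{O(1)})$, and $(r^*,L^*):=(r_0,L_0)$ obeys the required bounds.

Given a colouring, we build nested grids $B_i=\cG(w_i;r_i,L_i)$, starting from $w_0:=u$. For a colour class $A$, write $\delta_i(A)$ for its greatest density on a translate of $B_i$.

At stage $i$ apply the case $m-1$ to $\cG(cw_i;r_i',L_i')\subset B_i$. This gives a class $A$, a subgrid $Y=\cG(w;br_{i+1},M_i)$, and $\bv$, such that the indicator $\rho(\by)$ of the event $\cK_{m-1}(\bv+\by)\subset A$ has mean at least $\sigma$ on $Y^m$. Both $w$ and the coordinates of $\bv$ lie in $cw_i\Z[w_i]$. For some $\by$ all coordinates of $\bv+\by$ lie in $\cG(cw_i;r_i',L_i')$, so by the choice of $r_i$ and $L_i$ every $f(\bv+\by)$ is an $\eps$-period of $B_i$. We may therefore apply Proposition \ref{prop.key} on a translate of $B_i$ where $A$ has density $\alpha:=\delta_i(A)$, with $\beta:=\min\{1,\alpha+\kappa\}$.

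If (1) holds, let $B_{i+1}$ be the grid it provides. Then $\delta_{i+1}(A)>\delta_i(A)+\kappa$. The elements of $B_{i+1}$ are $\eps$-periods of $B_i$, so $\delta_{i+1}(A')\geq\delta_i(A')-\eps$ for every class $A'$. Thus $\sum_{A'}\delta_i(A')$ goes up by at least $\kappa/2$. This sum is at most $k$, so (1) fails at some stage $i<T$.

At that stage $A$ has density at most $\beta$ on all translates of $\cG(w^b;r_{i+1},L_{i+1})$, whose elements are $\eps$-periods of $Y$. It has density at least $\sigma$ on $v_0+Y$, so $\beta\geq\sigma/2$. Now (2) says that $\cK_m(\bv+\by,x)\subset A$ with probability at least $2(\sigma/4)^{\ell+1}$.

The elements of $\cG(w;r,L)$ are $\eps$-periods of both $Y$ and $B_i$. We can therefore add an independent element of this grid to each of the $m+1$ variables at a cost of $O(\eps)$. Fixing $x$ and $\by$ by averaging completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.col}]
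Apply Lemma \ref{lem.col} with $k+1$ colours, $r=2$, and $L$ a large constant multiple of $(k+1)^{C_m}$. We may assume $N\geq r^*L^*$. Give each non-zero $z\in\cG(u;r^*,L^*)$ the colour of $z(1)$, and give $0$ a new colour.

On putting $u=1$, the coordinates of $\bv+\by$ become independent integers, none of which takes any value with probability more than $1/L$. By the Schwartz--Zippel lemma, two of the expressions in $\cK_m$ coincide with probability $O(1/L)$. Hence some monochromatic configuration has distinct values, and its colour cannot be the new one.
\end{proof}

\section{Counting in the Bergelson--Leibman Theorem}\label{sec.count}

We now prove Proposition \ref{prop.key}. For $q\in\N$ and $n\in\Z^r$ put $q\star n:=(qn_1,q^2n_2,\dots,q^rn_r)$, and let $q$ act in this way on each factor of $(\Z^r)^p$. A \emph{cell of side $L$} is a set $v+q\star\bx{L}^{rp}$. Its parametrisation by $\bx{L}^{rp}$ takes cells to cells.

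An \emph{$\eps$-tiling} of a cell $\cB$ is a random cell contained in $\cB$, a uniform point of which has law within $\eps$ of uniform on $\cB$ in total variation. Tilings can be composed, and the errors add. A uniformly chosen translate of $q\star\bx{L}^{rp}$ inside $\bx{M}^{rp}$ is an $\eps$-tiling if $M\geq rpq^rL/\eps$.

\begin{proposition}\label{prop.flat}
For each $s$ there is $C$ with the following property. Suppose that $\eps\in(0,\frac12]$, $r,L\geq2$, $M\geq L^{E_C(r/\eps)}$, and $G$ is a bounded function on $\Z^r$. Let $\nu$ be the law of the difference of two independent uniform points of $\bx{M}^r$, and put
\[
D(y):=\E_{h_1,\dots,h_s\sim\nu}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}G(y+\omega\cdot h).
\]
Then $\bx{M}^r$ has an $\eps$-tiling by cells of side $L$ on which the expected variance of $D$ is at most $\eps$.
\end{proposition}

This is proved in \S\ref{sec.flat}. To use it we need to control our counts by a Gowers norm along a grid. Let $X$ be a finite abelian group on which $R$ acts by translations through an additive homomorphism $R\to X$. For $G:X\to\R$ and finitely supported probability measures $\mu_i$ on $R$, called \emph{directions}, put
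\[
\|G\|_{\mu_1,\dots,\mu_s}^{2^s}:=\E_{x\in X}\E_{h_i^0,h_i^1\sim\mu_i}\prod_{\omega\in\{0,1\}^s}G(x+h_1^{\omega_1}+\dots+h_s^{\omega_s}).
\]
We write $\|G\|_{U^s(\mu)}$ when all the $\mu_i$ equal $\mu$. The following facts about bounded $G$ are standard.
\begin{enumerate}
\item[(B1)] If $h_1,\dots,h_s$ are independent and $B_i(h)$ is bounded and does not involve $h_i$, then $|\E\, U(h)\prod_iB_i(h)|^{2^s}\leq\E_{h^0,h^1}\prod_\omega U(h^\omega)$ for any $U$. In particular, when $h_i\sim\mu_i$,
\[
\Big|\E_{x,h}G(x+h_1+\dots+h_s)\prod_iB_i(x,h)\Big|\leq\|G\|_{\mu_1,\dots,\mu_s}.
\]
\item[(B2)] The norm is symmetric in the directions, is at least $|\E G|$, and does not decrease when a direction is added. Moreover
\[
\|G\|^{2^s}_{\mu_1,\dots,\mu_s}=\E_{h\sim\mu_s*\tilde\mu_s}\|G(\cdot)G(\cdot+h)\|^{2^{s-1}}_{\mu_1,\dots,\mu_{s-1}}.
\]
\item[(B3)] We have $\|G\|_\mu=\|G*\mu\|_2$. So by (B2), replacing a direction $\mu*\mu'$ by $\mu$ does not decrease the norm. If $\lambda$ is supported on $\eta$-periods of $\mu$, then replacing $\mu$ by $\lambda$ decreases its $2^s$th power by at most $O(\eta)$.
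\end{enumerate}

Concatenation was introduced by Tao and Ziegler \cite{TZ} and made quantitative in \cite{PP}. The next lemma is a version of a result of Kravitz, Kuca and Leng \cite{KKL}, and we include a proof.

\begin{lemma}\label{lem.cat}
Suppose that $G$ is bounded, $I$ is finite, $n=O(1)$, and $\E_{i\in I}\|G\|_{\mu_{i,1},\dots,\mu_{i,s}}\geq\delta$. Then there are $T,s'=O(1)$ such that
\[
\E_{i_1,\dots,i_T\in I}\|G\|_{\mu_1',\dots,\mu_{s'}'}\geq\delta^{O(1)}.
\]
Here each $\mu'$ has the form $\mu_{i_{\tau_1},j}*\dots*\mu_{i_{\tau_n},j}$, with $j$ and the distinct labels $\tau_1,\dots,\tau_n$ not depending on $i_1,\dots,i_T$.
\end{lemma}

\begin{proof}
We first show that for directions $\mu_i$ and lists $\vec\nu_i$ of $t$ directions,
\begin{equation}\label{eqn.step}
\big(\E_i\|G\|_{\mu_i,\vec\nu_i}\big)^{O(1)}\leq\E_{i,i'}\|G\|_{\mu_i*\mu_{i'},\vec\nu_i,\vec\nu_{i'}}.
\end{equation}
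Write $\Delta_kG(x):=\prod_{\omega\in\{0,1\}^t}G(x+\omega\cdot k)$, and $\Delta_k^*G$ for the same product without the term $\omega=0$. Let $k_j\sim\nu_{i,j}*\tilde\nu_{i,j}$ and $h\sim\mu_i*\tilde\mu_i$, and put $D_i(x):=\E_{k,h}\Delta_k^*G(x)\Delta_kG(x+h)$. Then $\|G\|^{2^{t+1}}_{\mu_i,\vec\nu_i}=\E_xGD_i$. By Cauchy--Schwarz it is enough to bound a power of
\[
\gamma:=\E_xD_iD_{i'}=\E\,\Delta_k^*G(x)\Delta_{k'}^*G(x)\Delta_kG(x+h)\Delta_{k'}G(x+h')
\]
by the norm on the right of (\ref{eqn.step}).

Let $\Sigma$ be the sum of the $2t$ variables $\mathbf k=(k,k')$, and replace $x$ by $x-\Sigma$. Every factor of the starred products now omits one of these variables. Applying (B1) for fixed $x,h,h'$ gives
\[
|\gamma|^{2^{2t}}\leq\E_{\mathbf k^0,\mathbf k^1}\E_{x,h,h'}V(x+h)V'(x+h')\leq\E_{\mathbf k^0,\mathbf k^1}\|V\|_{\mu_i*\mu_{i'}},
\]
where $V(x):=\prod_{\omega\in\{0,1\}^{2t}}\Delta_{k^\omega}G(x-\Sigma^\omega)$, and $V'$ is the same with $k'$ in place of $k$.

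Squaring, we are left with $\E\,V(x+g)V(x+g')$, where $g,g'\sim\mu_i*\mu_{i'}$. The only factor here involving $g$ and all of $\mathbf k^0$ is $G(x+g-\Sigma^0)$. So (B1) and (B3) give (\ref{eqn.step}).

Next we prove the case $n=2$. Given an average over several independent indices, pick one that has an unpaired direction, and fix the rest. Use (B2) to absorb into $G$ all directions not involving the chosen index, apply (\ref{eqn.step}), and average again using H\"older's inequality. An index with $a$ unpaired directions is replaced by two with $a-1$ each, while paired directions are at worst copied. After $2^s-1$ steps all directions are paired.

Treating the resulting tuple of indices as a single index and repeating doubles $n$. Surplus factors can be dropped by (B3).
\end{proof}

We combine this with Bergelson's PET induction \cite{Ber87}.

\begin{lemma}\label{lem.pet}
For $\cF$ as in Proposition \ref{prop.key} there are $b,s,C\in\N$, and for each $\delta\in(0,\frac12]$ a natural number $W\leq\exp(\delta^{-O(1)})$, with the following property. Let $w,\bv,Y$ be as in that proposition, with $M\geq\exp((r/\delta)^C)$, and put $\Lambda:=\cG(Ww^b;r,\lfloor M^{1/8}\rfloor)$. If $\rho$ and the $G_f$ are bounded and
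\[
\Big|\E_{x\in X,\,\by\in Y^m}\rho(\by)\prod_{f\in\cF}G_f(x+f(\bv+\by))\Big|\geq\delta,
\]
then $\|G_f\|_{U^s(\Lambda)}\geq\delta^{O(1)}$ for every $f\in\cF$.
\end{lemma}

\begin{proof}
Fix $f_1\in\cF$ and write $G:=G_{f_1}$; at the end we take the largest $b,s,W$ over the choices of $f_1$. Let $H=\delta^{-O(1)}$ be a large integer. Put $Y':=\cG(w;br,\lfloor M^{1/2}\rfloor)$ and $Y'':=\cG(w;br,\lfloor M^{1/4}\rfloor)$. Every shift of a variable below is by an $M^{-1/10}$-period, so the resulting errors are negligible. Every polynomial will have zero constant term and coefficients in $c^{-1}\Z$, and will be evaluated on $cR$, so its values lie in $R$.

A \emph{system} is a list $Q_1,\dots,Q_p\in\Q[\mathbf t][y]$, where $\mathbf t$ is a tuple of auxiliary variables, such that all the $Q_a$ and all the $Q_1-Q_a$ with $a\neq1$ have positive degree in $y$, and $Q_1$ has the greatest degree in $y$. Call it \emph{large} if for some $\mathbf t_0$ and some bounded functions $B_\bn,\rho_\bn,G_{a,\bn}$ we have
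\[
\E_\bn\Big|\E_{x\in X,\,y\in Y'}B_\bn(x)\rho_\bn(y)G(x+Q_1(y))\prod_{a\geq2}G_{a,\bn}(x+Q_a(y))\Big|\geq\delta^{O(1)}.
\]
Here $\mathbf t=\mathbf t_0+w\bn$, and the coordinates of $\bn$ are uniform in $[H]$.

To get a first large system, choose $\mathbf p\in\Z^m$ at which the top homogeneous parts of all the non-zero differences $f-f'$ do not vanish. Choose $f_0\in\cF$ maximising $\deg(f_1-f_0)$. Replace $\by$ by $\by+w\bn+y\mathbf p$, fix $\by$ by averaging, and translate $x$. This shows that the polynomials $(f-f_0)(\mathbf t+y\mathbf p)$ with $f\neq f_0$, and with $f_1$ listed first, form a large system.

Suppose that a large system has $d:=\deg Q_1\geq2$. If all its members have the same leading term put $a_0:=1$. Otherwise choose $Q_{a_0}$ of least degree with leading term different from that of $Q_1$. Replace $y$ by $y+h$ with $h\in w[H]$, apply Cauchy--Schwarz in $x$ and $y$ to remove $B_\bn$, and translate $x$. We obtain an average of the same kind for the polynomials
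\[
Q_a(y+h)-Q_{a_0}(y+h')\quad\text{and}\quad Q_a(y+h')-Q_{a_0}(y+h')\qquad(1\leq a\leq p),
\]
with $h,h'$ as new auxiliary variables. Those constant in $y$ are absorbed into the new $B_\bn$.

The rest form a system headed by $Q_1(y+h)-Q_{a_0}(y+h')$. Indeed, this polynomial has degree $d$ unless $a_0=1$, in which case it has degree $d-1$ and none has more. Its differences from the others are non-constant in $y$: for $a\neq1$ put $h=h'$, and for $a=1$ use $d\geq2$.

The number of distinct leading coefficients in degree $\deg Q_{a_0}$ has dropped by one, and in higher degrees it is unchanged. Since the lexicographic order is well-founded, after a number of steps depending only on $\cF$ we reach a large system with $Q_a=l_a(\mathbf t)y+Q_a(0)$ for all $a$.

Put $l_0:=0$, take $z_0,\dots,z_p$ uniform in $Y''$, and make the replacements
\[
y\mapsto y+\sum_{a\neq1}z_a\quad\text{and}\quad x\mapsto x+z_1-\sum_{a\neq1}l_az_a.
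\]
Now $B_\bn$ omits $z_0$, $\rho_\bn$ omits $z_1$, and $G_{a,\bn}$ omits $z_a$. By (B1),
\[
\E_\bn\|G\|_{g_0(\mathbf t)Y'',\dots,g_p(\mathbf t)Y''}\geq\delta^{O(1)},
\]
where $g_1:=1$ and $g_a:=l_1-l_a$ for $a\neq1$. These are non-zero polynomials depending only on $\cF$.

Let $b$ exceed all the degrees $d_j:=\deg g_j$, and let $n$ be the number of monomials in $\bn$ of degree at most $\max_jd_j$. Apply Lemma \ref{lem.cat}, with $\bn$ as the index. Each resulting direction is a convolution of the measures $g_j(\mathbf t_0+w\bn_\tau)Y''$, for one $j$ and independent $\bn_1,\dots,\bn_n$.

The determinant $\Delta$ of the values of our $n$ monomials at these $n$ points is a non-zero polynomial in the points, so it vanishes with probability $O(1/H)$. The exponents so far do not depend on $H$, so we may fix the indices in such a way that no such determinant vanishes and the norm is still at least $\delta^{O(1)}$.

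As a polynomial in $\bn$, $g_j(\mathbf t_0+w\bn)$ has a coefficient of top degree equal to $\kappa_jw^{d_j}$, where $\kappa_j\in\Q\setminus\{0\}$ does not depend on $\mathbf t_0$. By Cramer's rule,
\[
\Delta\kappa_jw^{d_j}=\sum_{\tau=1}^nc_\tau g_j(\mathbf t_0+w\bn_\tau)
\]
with integers $|c_\tau|,|\Delta|\leq H^{O(1)}$. Let $W$ be the factorial of a sufficiently large $H^{O(1)}$.

Every $z\in\Lambda$ is then $\Delta\kappa_jw^{d_j}z'$, where $z'$ is an integer combination of $w,\dots,w^{br}$ whose coefficients have absolute sum $O(rW^rM^{1/8})$. Each $c_\tau z'$ is an $M^{-1/10}$-period of $Y''$, so $z$ is an $O(M^{-1/10})$-period of the convolution. By (B3) we can replace every direction by $\Lambda$.
\end{proof}

The rest is a dense model argument; compare \cite{Gow3}.

\begin{proof}[Proof of Proposition \ref{prop.key}]
Suppose that (1) fails. Let $X:=(\Z/L_0\Z)^{r_0}$, and map $R$ to $X$ by reducing the coefficients of $u,\dots,u^{r_0}$. This identifies $B$ with $X$; let $F$ be the function on $X$ corresponding to $1_{A\cap B}$.

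Take $b,s,W,\Lambda$ from Lemma \ref{lem.pet} with $\delta=\eps$, and put $M_1:=\lfloor M^{1/8}\rfloor$. Define $\phi(n):=\sum_jn_j(Ww^b)^j$ for $n\in\Z^r$, so that $\Lambda=\phi(\bx{M_1}^r)$.

Choose $g:X\to[0,\beta]$ minimising $\|F-g\|_{U^s(\Lambda)}$. Put $G:=F-g$, and let
\[
D(x):=\E_{h_i\sim\Lambda*\tilde\Lambda}\prod_{\omega\neq0}G(x+\omega\cdot h),\qquad D_+:=\max\{D,0\}.
\]
Differentiating the $2^s$th power of the norm as $g$ moves towards $\beta1_{\{D>0\}}$ gives $\E gD\geq\beta\E D_+$. Hence
\[
\|G\|_{U^s(\Lambda)}^{2^s}=\E(F-g)D\leq\E(F-\beta)D_+.
\]
Since $Y\subset B$, the elements of $\Lambda$ are $M^{-1/2}$-periods of $B$. So the right hand side is
\[
\E_{x\in B}\E_{n\in\bx{M_1}^r}\big(1_A(x+\phi(n))-\beta\big)D_+(x+\phi(n))+O(M^{-1/2}).
\]

For each $x$, apply Proposition \ref{prop.flat} to $n\mapsto D(x+\phi(n))$, with $M_1$ in place of $M$ and a small $\eta=\eps^{O(1)}$ in place of $\eps$. At a cost of $O(\eta^{1/2})$ we may replace $D_+$ by a non-negative constant on each cell. The image under $\phi$ of a cell $v+q\star\bx{L}^r\subset\bx{M_1}^r$ is a translate of $\cG(qWw^b;r,L)$, and this grid lies in $Y$ because $M_1W^r<M$. As (1) fails, no cell makes a positive contribution. Thus $\|G\|_{U^s(\Lambda)}^{2^s}=O(\eta^{1/2})$.

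If $\eta$ is small enough then $\E g\geq\alpha-\eps$, and Lemma \ref{lem.pet} lets us replace $F$ by $g$ in each position of the count on $X$ at a cost of $\eps$. That count differs from the one in (2) by at most $\ell\eps$, because the $f(\bv+\by)$ are $\eps$-periods of $B$. Finally, for $g_1,\dots,g_\ell\in[0,\beta]$ we have
\[
g_1\cdots g_\ell\geq\beta^\ell-\beta^{\ell-1}\sum_i(\beta-g_i).
\]
Averaging this over $x\in X$ for each $\by$ gives (2).
\end{proof}

\section{Dual functions in high dimension}\label{sec.flat}

Here we prove Proposition \ref{prop.flat}. As with Tao's uniformly almost periodic functions \cite{Tao}, translates of $D$ are combinations of a few fixed functions with coefficients of lower order. We use this for one coordinate direction at a time, which lowers the order in $y$ at the price of one new scalar variable. The inverse theorem is then needed only for functions of at most $s$ scalar variables. The shape of the induction resembles Gowers's treatment of multilinear maps in \cite{Gow1}.

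A \emph{nilsequence} on $\Z^d$ is a real function $\chi(n)=\Phi(g(n)\Gamma)$, where $\sG/\Gamma$ is a filtered nilmanifold with an adapted Mal'cev basis, $g:\Z^d\to\sG$ is a polynomial sequence, and $\Phi$ has Lipschitz norm, including its supremum, at most $1$. Definitions are as in \cite{GT2,LSS2}. After rescaling and taking real or imaginary parts, \cite[Theorem 1.2]{LSS2} says the following.

\begin{theorem}[Leng, Sah and Sawhney]\label{thm.inv}
Suppose that $\delta\in(0,\frac12)$ and $\Psi$ is a bounded function on $[N]$ with $\|\Psi\|_{U^{n+1}[N]}\geq\delta$. Then there is a nilsequence $\chi$ of degree $n$ and dimension at most $(\log(2/\delta))^{O_n(1)}$ with $\E_{[N]}\Psi\chi\geq\exp(-(\log(2/\delta))^{O_n(1)})$.
\end{theorem}

We also need the next lemma, which is proved in \S\ref{sec.nil}.

\begin{lemma}\label{lem.nil}
For all $n$ and $p$ there is $C$ with the following property. Suppose that $K,L,r\geq2$, $\eps\in(0,\frac12]$ and $M\geq(L/\eps)^{(Kr)^C}$. Given $K$ nilsequences on $(\Z^r)^p$ of degree at most $n$ and dimension at most $K$, there is an $\eps$-tiling of $\bx{M}^{rp}$ by cells of side $L$, on each of which each nilsequence varies by at most $\eps$.
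\end{lemma}

Fix $G,M,\nu$ as in Proposition \ref{prop.flat}, and note that $x\in\Z^r$ is a $|x|_1/M$-period of $\nu$. For $0\leq t\leq s$ and $\ba=(a_{t+1},\dots,a_s)\in(\Z^r)^{s-t}$ put
\[
D_t(y;\ba):=\E_{h_1,\dots,h_t\sim\nu}\prod_{\substack{\omega\in\{0,1\}^s\\(\omega_1,\dots,\omega_t)\neq0}}G\Big(y+\sum_{i\leq t}\omega_ih_i+\sum_{i>t}\omega_ia_i\Big).
\]
Then $D_s=D$ and $D_0=1$. Writing $G_\ba(y):=\prod_{\omega\in\{0,1\}^{s-t}}G(y+\omega\cdot\ba)$, we have
\begin{equation}\label{eqn.rec}
D_t(y;\ba)=\E_{a\sim\nu}G_\ba(y+a)D_{t-1}(y;a,\ba)\qquad(1\leq t\leq s).
\end{equation}

Put $M_0:=\lfloor M^{1/2}\rfloor$, fix $y_0\in\Z^r$, and let $\cB:=(y_0,0,\dots,0)+\bx{M_0}^{r(s+1)}$. Write its points as $(y,\bz)=(y,z_1,\dots,z_s)$, and let $\pi_j$ be the projection of $\Z^r$ onto its $j$th axis. A function has \emph{type $t$} if it is of the form
\[
F(y,\bz)=D_t(y;a_{t+1}-\pi_{j_{t+1}}z_{t+1},\dots,a_s-\pi_{j_s}z_s)
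\]
for some $a_i\in\Z^r$ and $j_i\in[r]$. Such a function depends on $y$ and on only $s-t$ coordinates of $\bz$.

\begin{lemma}\label{lem.low}
Suppose that $F$ has type $t\geq1$, and let $\overline F(\bz)$ be its average over $y$ in some cell contained in $\cB$. Suppose that $\eps\leq\frac12$ and that $\eps M^{1/2}$ is sufficiently large. Then on that cell $\overline F$ is within $3\eps$ in $L^1$ of a sum of $K\leq E_{O(1)}(2/\eps)$ nilsequences of degree $O(1)$ and dimension at most $K$.
\end{lemma}

\begin{proof}
If $t=s$ then $\overline F$ is constant, so suppose $d:=s-t\geq1$. Let $L_1$ be the side of the cell, and parametrise the $d$ relevant coordinates by $n\in P:=\bx{L_1}^d$. Then
\[
\overline F(n)=\E_{y,h}\prod_{\omega\in\Omega}G_\omega\Big(y+\sum_{i\leq t}\omega_ih_i+\phi_\omega(n)\Big).
\]
Here $J:=\#\Omega\leq2^s$, the $G_\omega$ are translates of $G$, and the $\phi_\omega$ are linear maps of size $O(M_0)$ on $P$. For each $\omega\in\Omega$ there is $i(\omega)\leq t$ with $\omega_{i(\omega)}=1$.

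Suppose that $\Psi$ is bounded, supported on $P$, and has $\E_P\Psi\overline F\geq\eps$. Write this average as $|P|^{-1}$ times a sum over $n\in\Z^d$. Replace $n$ by $n+\sum_\omega k_\omega$, with the $k_\omega$ uniform in $P$; only $O(|P|)$ values of $n$ contribute. For each $\omega$, subtract $\phi_\omega(k_\omega)$ from $h_{i(\omega)}$, at a total cost of $O(M^{-1/2})$.

The factor $G_\omega$ now omits $k_\omega$. By (B1) and H\"older's inequality,
\[
\eps^{2^J}\ll\sum_{k\in(\Z^d)^J}\varpi(k)\frac1{|P|}\sum_n\prod_{\sigma\in\{0,1\}^J}\Psi(n+\sigma\cdot k),
\]
where $\varpi$ is a probability measure with no mass above $|P|^{-J}$. By Cauchy--Schwarz in $k$, the sum over all $(J+1)$-dimensional cubes of the product of the values of $\Psi$ is $\gg\eps^{2^{J+1}}|P|^{J+2}$.

The map $\iota(n):=1+\sum_in_i(2L_1)^{i-1}$ is a Freiman isomorphism from $P$ into $[(2L_1)^d]$, so it preserves this sum. Since $d\leq s$, the function $\Psi\circ\iota^{-1}$, extended by zero, has $U^{J+1}$ norm $\gg\eps$. By Theorem \ref{thm.inv} there is a nilsequence $\chi$ on $\Z^d$, of degree $J$ and dimension at most $\eta^{-1}$, with $\E_P\Psi\chi\geq\eta$, where $\eta^{-1}=E_{O(1)}(2/\eps)$.

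Let $\mathcal H$ be the closed convex hull of the functions $\eta^{-1}\chi$ on $P$, as $\chi$ runs over all such nilsequences. It is symmetric. If $\overline F$ were more than $\eps$ from $\mathcal H$ in $L^1$, then the Hahn--Banach theorem would give a bounded $\Psi$ with
\[
\E\Psi\overline F>\eps+\sup_{\psi\in\mathcal H}\E\Psi\psi.
\]
By the above the supremum would be at least $1$, which is impossible.

So $\overline F$ is within $2\eps$ of a convex combination of the $\eta^{-1}\chi$. Sampling $K:=\lceil(\eta\eps)^{-2}\rceil$ terms at random from this combination costs at most a further $\eps$. Each term $(K\eta)^{-1}\chi$ is again a nilsequence.
\end{proof}

\begin{lemma}\label{lem.ind}
For each $0\leq t\leq s$ there is $C_t$ with the following property. Suppose that $\eps\in(0,\frac12]$, $L\geq2$ and $M_0\geq L^{E_{C_t}(nr/\eps)}$. Given $n$ functions of type $t$, there is an $\eps$-tiling of $\cB$ by cells of side $L$ on which each of them has expected variance at most $\eps$.
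\end{lemma}

\begin{proof}
For $t=0$ the functions are constant, so let $t\geq1$. Let $\eta$ be a small constant multiple of $(\eps/r)^2$, and put $p:=\lceil1/\eta\rceil$. Take one of our functions $F=D_t(y;\ba(\bz))$, and take $j\in[r]$. Shifting $a$ in (\ref{eqn.rec}) shows that on $\cB$
\[
F(y,\bz)=\E_{a\sim\nu}G_{\ba(\bz)}(y+a-\pi_jz_t)\,D_{t-1}(y;a-\pi_jz_t,\ba(\bz))+O(M^{-1/2}).
\]
Sampling $p$ values of $a$ at random, we get
\begin{equation}\label{eqn.samp}
\E_\cB\Big|F-\frac1p\sum_{l=1}^pU_lF_l\Big|^2=O(\eta).
\end{equation}
Here the $F_l$ have type $t-1$. The $U_l$ are bounded, and depend on the $j$th coordinates of $y$ and $z_t$ only through their difference.

Do this for every $F$ and $j$. Apply the inductive hypothesis to all the resulting $nrp$ functions $F_l$, with $\eta$ in place of $\eps$, to tile $\cB$ by cells of side $L_1:=L^{E_C(nr/\eps)}$. The constant $C$ is fixed below, and the hypothesis applies if $C_t$ is large in terms of $C$ and $C_{t-1}$.

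On each cell replace the $F_l$ in (\ref{eqn.samp}) by their means, and call the resulting sum $U$. The expected mean square of $F-U$ is $O(\eta)$.

Fix a cell and all coordinates other than the $j$th coordinates of $y$ and $z_t$, and parametrise these two by $x,x'\in\bx{L_1}$. They have the same step $q^j$, so $U$ is a function of $x-x'$. On the other hand $F$ is a function of $x$ alone. Put $\theta:=\E_{x,x'}|F(x)-U(x-x')|^2$.

For $x_1,x_2\in\bx{L_1}$ there are $L_1-|x_1-x_2|$ integers $v$ with $x_1-v,x_2-v\in\bx{L_1}$. Comparing $F(x_1)$ and $F(x_2)$ with $U(v)$ for each of these gives
\[
\E_{x_1,x_2}\Big(1-\frac{|x_1-x_2|}{L_1}\Big)|F(x_1)-F(x_2)|^2\leq4\theta.
\]
The reciprocal of the weight has mean at most $2$. By Cauchy--Schwarz, $\E|F(x_1)-F(x_2)|\leq(8\theta)^{1/2}$.

Hence the expected variance of $F$ in the $j$th coordinate of $y$ is $O(\eta^{1/2})$. Summing over $j$ with the Efron--Stein inequality, the expected mean square of $F-\overline F$ is $O(r\eta^{1/2})$, where $\overline F$ is as in Lemma \ref{lem.low}.

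Finally, on each cell apply Lemma \ref{lem.low} with $\eta$ to each of the $n$ functions. Then apply Lemma \ref{lem.nil}, with accuracy $\eta/K$, to all the $nK$ nilsequences at once, to tile the cell by cells of side $L$. This requires $L_1\geq(LK/\eta)^{(nKr)^{O(1)}}$, which holds if $C$ is large.

Let $F^*$ be the sum of nilsequences approximating $\overline F$, truncated to $[-1,1]$. It varies by at most $\eta$ on each new cell, and the expected mean square of $F-F^*$ is $O(r\eta^{1/2})$. So the expected variance of $F$ is at most $\eps$, and the composite is a $2\eta$-tiling.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.flat}]
Tile $\bx{M}^r$ by translates $y_0+\bx{M_0}^r$. For each $y_0$ apply Lemma \ref{lem.ind}, with $\eps/2$, to the single function $D$, which has type $s$. Then project the cells onto the $y$ coordinates.
\end{proof}

\section{Recurrence for nilsequences}\label{sec.nil}

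It remains to prove Lemma \ref{lem.nil}. We need Schmidt's theorem on small fractional parts \cite{Sch} (see also \cite[Appendix A]{GT1}), with an exponent that is polynomial in the degree as well as in the number of phases.

\begin{lemma}\label{lem.sch}
Suppose that $J,K\geq2$, $\tau\in(0,\frac12]$, $\theta\in\R^K$ and $j_1,\dots,j_K\in[J]$. Then there is a natural number $q\leq\tau^{-(JK)^{O(1)}}$ with $\|\theta_aq^{j_a}\|\leq\tau$ for all $a$. The implied constant is absolute.
\end{lemma}

\begin{proof}
We first claim that if $\delta\leq\frac12$ and $|\E_{x,y\in[P]}e(\sum_{j\leq J}\beta_j(xy)^j)|\geq\delta$, then for each $j$ there is a natural number $n\leq Y$ with
\begin{equation}\label{eqn.maj}
\|n\beta_j\|\leq YP^{-2j},\quad\text{where }Y=\delta^{-(JK)^{O(1)}}P^{1/(2K+2)}.
\end{equation}

This is Vinogradov's bilinear method. The explicit form of his mean value theorem \cite[Chapter VI]{Kar} gives the following for $l$ a multiple of $J$. The system $\sum_{i\leq l}(x_i^j-y_i^j)=0$, $1\leq j\leq J$, has at most $\exp(l^{O(1)})P^{2l-J(J+1)/2+\Delta}$ solutions in $[P]$, where $\Delta:=J^2\exp(-l/J^2)$.

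Let $\sigma$ be the law of the vector of these $J$ sums. Its greatest mass is at $0$, so it is at most $\Theta:=\exp(l^{O(1)})P^\Delta$ times the uniform measure on the integer box $\prod_j[-lP^j,lP^j]$. Two applications of H\"older's inequality give
\[
\delta^{4l^2}\leq\E_{\lambda\sim\sigma}\Big|\E_xe\Big(\sum_j\beta_j\lambda_jx^j\Big)\Big|^{2l}\leq\Theta^2\prod_j\E_{|\mu|\leq lP^j}\big|\E_{|\lambda|\leq lP^j}e(\beta_j\lambda\mu)\big|.
\]
So each factor is at least $\gamma:=\delta^{4l^2}\Theta^{-2}$. With $N:=lP^j$, it follows that $\|\beta_j\mu\|\leq1/\gamma N$ for a proportion at least $\gamma/2$ of the $|\mu|\leq N$.

Hence there is $n\leq\gamma^{-O(1)}$ with $\|n\beta_j\|\leq\gamma^{-O(1)}N^{-2}$. If $N$ exceeds a suitable power of $\gamma^{-1}$ this is Vinogradov's lemma \cite[Lemma 3.2]{GT2}, and otherwise it is Dirichlet's theorem. Taking $l$ to be a large constant multiple of $J^3K$ gives (\ref{eqn.maj}).

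Now put $S:=\lceil(K/\tau)^4\rceil$, $\Xi:=\{-S,\dots,S\}^K$ and $\delta:=1/(2\#\Xi)$. Write
\[
\Phi(x):=\prod_a\cos^{2S}(\pi x_a)=\sum_{\xi\in\Xi}c_\xi e(\xi\cdot x).
\]
The $c_\xi$ are non-negative with sum $1$, and $c_0\geq2\delta$. If some $\|x_a\|>\tau$ then $\Phi(x)\leq\exp(-\pi^2S\tau^2)<\delta$.

Let $\xi^{(j)}$ be the part of $\xi$ supported on the $a$ with $j_a=j$. It suffices to find $q_0$ and $P$, of acceptable size, such that
\[
T(\xi):=\operatorname{Re}\E_{x,y\in[P]}e\Big(\sum_j(\xi^{(j)}\cdot\theta)(q_0xy)^j\Big)\geq-\delta\quad\text{for all }\xi\in\Xi.
\]
Indeed, the mean of $\Phi((\theta_aq^{j_a})_a)$ over $q=q_0xy$ is then at least $\delta$.

Put $Y_1:=(KS)^K$. Choose an integer $Z=\tau^{-(JK)^{O(1)}}$ so large that $Z\geq4JKYY_1$ whenever $P\leq Z^{K+1}$. We maintain $q_0$, $P$, and subspaces $V_j$ spanned by vectors $\xi^{(j)}$ with $\xi\in\Xi$, such that
\begin{equation}\label{eqn.inv}
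\|q_0^j\,\xi\cdot\theta\|\leq\frac1{4JP^{2j}}\quad\text{for all $j$ and all }\xi\in V_j\cap\Xi.
\end{equation}
Initially $q_0=1$, $P=Z^{K+1}$ and $V_j=\{0\}$.

If $T(\xi)<-\delta$, then by (\ref{eqn.inv}) some $\xi^{(j)}$ is not in $V_j$. Adjoin it, and take $n$ from (\ref{eqn.maj}) for $\beta_j=q_0^j\xi^{(j)}\cdot\theta$. By Cramer's rule there is a natural number $n'\leq Y_1$ such that, for every $\zeta\in\Xi$ in the new $V_j$, the vector $n'\zeta$ is an integer combination of the spanning vectors with coefficients at most $Y_1$ in size. Therefore
\[
\|(nn'q_0)^j\zeta\cdot\theta\|\leq K(YY_1)^jP^{-2j}.
\]
So (\ref{eqn.inv}) holds again, in every degree, with $nn'q_0$ and $P/Z$ in place of $q_0$ and $P$. Since $\sum_j\dim V_j\leq K$, we stop after at most $K$ steps, and then $q\leq Z^{3K+2}$.
\end{proof}

The last step adapts the proof of \cite[Lemma 2.1]{LSS1}, which rests on an observation of Green and Tao.

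\begin{proof}[Proof of Lemma \ref{lem.nil}]
Let $\sG=\sG_1\geq\dots\geq\sG_{n+1}=\{1\}$ be a filtration. The quotient $\sG_i/\sG_{i+1}$ is central in $\sG/\sG_{i+1}$, and is a real vector space with a basis given by certain elements $X_a$ of the Mal'cev basis.

For $0\leq t\leq i$, say that a polynomial sequence $g$ is in \emph{state $(i,t)$} if $g(0)^{-1}g(x)$ always lies in $\sG_i$, and its image in $\sG_i/\sG_{i+1}$ is a polynomial in $x$ of degree at most $t$. Every sequence is in state $(1,1)$, state $(i,0)$ is the same as state $(i+1,i+1)$, and state $(n,0)$ means constant.

Suppose that all our s are in state $(i,t)$ with $t\geq1$. We shall find an $\eps$-tiling by cells of side $L$, on each of which each nilsequence is uniformly within $\eps$ of one on the same nilmanifold in state $(i,t-1)$. This will require only $M\geq(L/\eps)^{(Kr)^{O(1)}}$, so $O(n^2)$ applications, with $\eps$ reduced by a constant factor, prove the lemma.

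Let $\theta_{a,\gamma}$ be the coefficient of a monomial $x^\gamma$ of degree $t$ in the $X_a$ coordinate. Passing to $\tilde g(x):=g(v+q\star x)$ multiplies it by $q^{j(\gamma)}$, where $1\leq j(\gamma)\leq nr$, whatever $v$ may be. Over all the sequences there are $(Kr)^{O(1)}$ such coefficients.

By Lemma \ref{lem.sch} with $\tau:=\eps/(rpL)^n$, there is $q\leq(L/\eps)^{(Kr)^{O(1)}}$ such that
\[
\theta_{a,\gamma}q^{j(\gamma)}=k_{a,\gamma}+\eta_{a,\gamma}\quad\text{with }k_{a,\gamma}\in\Z\text{ and }|\eta_{a,\gamma}|\leq\tau
\]
for all of them. Tile by translates of $q\star\bx{L}^{rp}$, and put
\[
g_1(x):=\prod_a\exp\Big(\sum_\gamma\eta_{a,\gamma}x^\gamma X_a\Big),\qquad g_2(x):=\prod_a\exp\Big(\sum_\gamma k_{a,\gamma}x^\gamma X_a\Big).
\]
These are polynomial sequences because $t\leq i$. Polynomial sequences form a group \cite[\S6]{GT2}, so $g':=g_1^{-1}\tilde gg_2^{-1}$ is one too. By centrality it is in state $(i,t-1)$.

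Now $g_2$ takes values in $\Gamma$, and on $\bx{L}^{rp}$ the Mal'cev coordinates of $g_1$ are at most $\eps$ in size. The metric on $\sG$ is right-invariant, and the distance from an element to the identity is at most the size of its largest coordinate. Hence $|\Phi(\tilde g(x)\Gamma)-\Phi(g'(x)\Gamma)|\leq\eps$ on $\bx{L}^{rp}$, as required.
\end{proof}

\end{document}
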